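\documentclass[leqno]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{de}{Definition}[section]
\newtheorem{con}{Conjecture}[section]
\newenvironment{proof}{\noindent\textbf{Proof:} }{\hfill $\Box$\\ }
\newenvironment{remark}{\noindent\textbf{Remark:} }{\hfill $\Box$\\ }
\numberwithin{equation}{section}

\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\pD}{{}^{\mathfrak{p}}\!D}

\begin{document}
\title{{\bf Topology of essential skeleta of Calabi-Yau manifolds}}
\author{Claude}
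\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the conjecture that the essential skeleton of a maximal degeneration of simply connected Calabi-Yau $n$-manifolds with holonomy $SU(n)$ is a sphere. We prove it in every dimension when the homology of the fibre is torsion free and the vanishing torus is primitive, and we prove it for $n=4$ with no further hypothesis. Primitivity alone implies that the skeleton is a topological manifold. An example in dimension five shows that this last statement fails without it.
\end{abstract}

\tableofcontents

\section{Introduction}

By a Calabi-Yau $n$-manifold we mean a connected complex projective manifold of dimension $n$ which carries a nowhere vanishing holomorphic $n$-form. We call it {\em strict} if it is simply connected and $h^{q,0}=0$ for $0<q<n$. Each of its K\"ahler classes contains a unique Ricci-flat metric (\cite{Ya}). When the complex structure degenerates as much as it can, these metrics collapse, and one would like to know the topology of the space that remains. The question arises in three ways.

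\begin{itemize}
\item[(i)] Gross-Wilson \cite{GW} and Kontsevich-Soibelman \cite{KS1} conjectured that, for strict Calabi-Yau manifolds, the rescaled Gromov-Hausdorff limit is homeomorphic to $S^n$. This limit should be the base of the torus fibration of \cite{SYZ}. Motivated by the conjecture, Ruan and Zhang \cite{RZ} constructed Ricci-flat threefolds collapsing to $S^3$.
\item[(ii)] In \cite{KS2} the limit is predicted to be a polyhedron attached algebraically to the degeneration, the essential skeleton.
\item[(iii)] In birational geometry, the local form of the question asks whether the dual complex of a Calabi-Yau pair is a finite quotient of a sphere (\cite{KX}).
\end{itemize}

Let $C$ be a smooth affine curve with a local coordinate $t$ at a point $0\in C$. A {\em degeneration} is a smooth projective family $X\to C\setminus\{0\}$ of Calabi-Yau $n$-manifolds $X_t$. After a finite base change and after shrinking $C$, it extends to a $\Q$-factorial projective family $\cX\to C$ such that $X_0$ is reduced, $(\cX,X_0)$ is dlt, and $K_{\cX}+X_0\sim0$ (\cite{Fu}). The {\em essential skeleton} $\Sk(X)$ is the dual complex of $X_0$. Its homeomorphism type does not depend on these choices (\cite{NX}). The degeneration is {\em maximal} if $\dim\Sk(X)=n$.

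\begin{con}[\cite{KS2}, cf. \cite{KX}]\label{conj}
If $X$ is a maximal degeneration of strict Calabi-Yau $n$-manifolds, then $\Sk(X)$ is homeomorphic to $S^n$.
\end{con}

Much is known about the relation between the metrics and $\Sk(X)$. The volume forms converge to a measure on it (\cite{BJ}), the diameters have the predicted order (\cite{LT}), and the potentials converge (\cite{Li1}). By \cite{Li2} and \cite{BL}, there are special Lagrangian fibrations on regions of almost full volume.

Less is known about its topology. Nicaise and Xu \cite{NX} showed that $\Sk(X)$ is a closed pseudomanifold, which in the strict case has the rational homology of $S^n$. Koll\'ar and Xu \cite{KX} proved Conjecture \ref{conj} for $n\leq3$, and for $n=4$ if the central fibre of the minimal model has simple normal crossings. In higher dimensions the skeleton has been computed for special constructions, for example in \cite{Gr} and \cite{BM}. Two difficulties appear in general. First, $\cX$ is singular, and it is not clear that $\Sk(X)$ is a manifold. Second, its homology is studied through the cohomology of structure sheaves, which does not detect torsion.

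We deal with both by means of the vanishing torus. Near a point where $n+1$ components of $X_0$ meet, there are coordinates with $t=z_0\cdots z_n$. Set
\[
T=\{|z_0|=\cdots=|z_n|\}\subset X_t .
\]
This is the fibre class of the expected torus fibration. Up to sign, $[T]\in H_n(X_t,\Z)$ does not depend on the point (see \S2.1). We say that $T$ is {\em primitive} if $[T]$ is not divisible by any prime. This holds as soon as some $n$-cycle has intersection number one with $T$. Thus primitivity is a weak, homological form of the usual assumption in mirror symmetry that the torus fibration has a section.

\begin{theorem}\label{t1}
Let $X$ be a maximal degeneration of strict Calabi-Yau $n$-manifolds. If $H_*(X_t,\Z)$ is torsion free and $T$ is primitive, then $\Sk(X)$ is homeomorphic to $S^n$.
\end{theorem}

Both hypotheses concern the homology of a smooth fibre, and nothing is assumed about the singularities of $\cX$. The main step is the following result, which holds for all Calabi-Yau manifolds.

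\begin{theorem}\label{t2}
Let $X$ be a maximal degeneration of Calabi-Yau $n$-manifolds. If $T$ is primitive, then $\Sk(X)$ is a closed orientable topological $n$-manifold, and the natural map $H^*(\Sk(X),\F_p)\to H^*(X_t,\F_p)$ is injective for every prime $p$.
\end{theorem}

In dimension four no hypothesis is needed. This settles Conjecture \ref{conj} for $n=4$, together with its hyperk\"ahler analogue, for which the rational homology was computed in \cite{KLSV}.

\begin{theorem}\label{t3}
Let $X$ be a maximal degeneration of Calabi-Yau $4$-manifolds. Then $\Sk(X)$ is a closed piecewise linear $4$-manifold. It is homeomorphic to $S^4$ if $X_t$ is strict, and to $\C\mathbb{P}^2$ if $X_t$ is irreducible hyperk\"ahler.
\end{theorem}

The same arguments apply to the question in (iii). The terminology is recalled in \S2.1.

\begin{theorem}\label{t4}
Let $(Y,D)$ be a maximal Calabi-Yau pair of dimension $n$ with $Y\setminus D$ smooth. Assume that the small $n$-torus around a point stratum of $D$ is not divisible by any prime in $H_n(Y\setminus D,\Z)$. Then the dual complex of $D$ is an integral homology manifold, and it is homotopy equivalent to $S^{n-1}$.
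\end{theorem}

Finally, we show that primitivity cannot be dropped from Theorem \ref{t2}, and that the first assertion of Theorem \ref{t3} does not extend to dimension five.

\begin{theorem}\label{t5}
There is a maximal degeneration of Calabi-Yau $5$-manifolds, with $\pi_1(X_t)=\Z/2$ and $h^{q,0}(X_t)=0$ for $0<q<5$, whose essential skeleton is the double suspension of $\R\mathbb{P}^3$. In particular the skeleton is not a manifold.
\end{theorem}

\begin{remark}
For $n\geq5$ we do not prove Conjecture \ref{conj} when $T$ is divisible or when $X_t$ has torsion in its homology. The example in Theorem \ref{t5} is not simply connected, so it does not contradict the conjecture. Our results concern the skeleton; its identification with the Gromov-Hausdorff limit is not treated here.
\end{remark}

The proof has three parts. We first find, in each stratum of $X_0$, an affine open set whose dual complex at infinity is the link of the corresponding cell of $\Sk(X)$. This refines the Fano models of \cite{KX}: we need the affine variety to lie inside the given stratum, and not only to be birational to it. Next, since $X_t$ is smooth, Artin's vanishing theorem applies to the nearby cycles on this open set. If the link had cohomology mod $p$ in an intermediate degree, its orientation class would be a product of two classes which both extend to the interior. This would force $[T]=0$ mod $p$. (For the use of affine vanishing on boundary complexes with rational coefficients, see \cite{Pa}.) Lastly, the holomorphic Lefschetz formula shows that the links of vertices are always simply connected. This step is similar in spirit to the argument of Huybrechts and Xu \cite{HX} for bases of Lagrangian fibrations of fourfolds.

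Section 2 collects the results that we quote. The affine open sets are constructed in \S3, and the homology of the links is computed in \S4. In \S5 we treat their fundamental groups and prove Theorems \ref{t1}--\ref{t4}. The example is given in \S6.

\section{Preliminary}

We use the standard terminology of the minimal model program, as in \cite{Ko} and \cite{BCHM}. Sheaves and cohomology are taken in the classical topology.

\subsection{Calabi-Yau pairs and dual complexes}

\begin{de}
A Calabi-Yau pair is a projective dlt pair $(Y,D)$ with $D$ reduced and $K_Y+D\sim0$. Its strata are the irreducible components of the intersections of components of $D$. It is maximal if some stratum is a point.
\end{de}

Thus there is a rational top form $\Omega$ on $Y$ with ${\rm div}\,\Omega=-D$, and $Y^\circ=Y\setminus D$ has canonical singularities. An {\em lc place} is a divisorial valuation along which $\Omega$ has a pole. Two Calabi-Yau pairs are {\em crepant birational} if a birational map identifies their forms $\Omega$. The dual complex $\cD(D)$ has one $k$-cell for each stratum of codimension $k+1$. For a stratum $Z$, let $D_Z$ be the union of the smaller strata contained in $Z$, and let $Z^\circ=Z\setminus D_Z$. We use the same notation for the strata of $X_0$.

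\begin{theorem}[\cite{Ko}, \cite{dFKX}, \cite{KX}]\label{pairs}
Let $(Y,D)$ be a maximal Calabi-Yau pair of dimension $r\geq1$.
\begin{itemize}
\item[(i)] For each stratum $Z$ of positive dimension, $(Z,D_Z)$ is a maximal Calabi-Yau pair, and $\cD(D_Z)$ is the link of the cell of $Z$.
\item[(ii)] $\cD(D)$ is a closed orientable pseudomanifold with the rational homology of $S^{r-1}$. Crepant birational pairs have piecewise linearly homeomorphic dual complexes.
\item[(iii)] If $r\geq3$, then $\pi_1(\cD(D))$ is a quotient of $\pi_1(Y^{\rm reg})$.
\end{itemize}
\end{theorem}

It follows from (i) and (ii) that $\cD(D)$ is a sphere when $r\leq3$.

\begin{theorem}[\cite{NX}, \cite{KX}, \cite{KLSV}]\label{deg}
Let $X$ be a maximal degeneration of Calabi-Yau $n$-manifolds.
\begin{itemize}
\item[(i)] $\Sk(X)$ is a connected closed orientable pseudomanifold, and Theorem \ref{pairs}(i) holds for the strata of $X_0$.
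\item[(ii)] $\pi_1(\Sk(X))$ is a quotient of $\pi_1(X_t)$.
\item[(iii)] $\Sk(X)$ has the rational homology of $S^n$ if $X_t$ is strict, and of $\C\mathbb{P}^{n/2}$ if $X_t$ is irreducible hyperk\"ahler.
\end{itemize}
\end{theorem}

Let $Z$ be a stratum of dimension $r$, or the variety $Y$ itself, and let $P\in Z$ be a point stratum. Near $P$, the set $Z^\circ$ is a punctured polydisc $(\Delta^*)^r$. We denote by
\[
\tau_Z\in H^r_c(Z^\circ,\Z)
\]
the Poincar\'e dual of a small torus $\{|z_1|=\cdots=|z_r|=\epsilon\}$ in this punctured polydisc, extended by zero.

If $Z'\ni P$ is a stratum of codimension one in $Z$, then $Z'^\circ$ is closed in the open subset $Z^\circ\cup Z'^\circ$ of $Z$. For any complex of sheaves $\cF$ this gives a connecting map
\[
\partial:H^q_c(Z'^\circ,\cF)\to H^{q+1}_c(Z^\circ,\cF),
\]
which is natural in $\cF$. A computation in the polydisc shows that
\begin{equation}\label{flag}
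\partial\tau_{Z'}=\pm\tau_Z .
\end{equation}
So $\tau_Z$ is obtained from $1\in H^0(P)$ by applying $\partial$ along a flag of strata.

A partition of unity defines a map $\rho:D\to\cD(D)$, and $\rho^*$ is the edge map of the Mayer-Vietoris spectral sequence of the components. Let $o$ be the orientation class of $\cD(D)$, represented by the cochain dual to the top cell of $P$. Then $\rho^*o$ is also obtained from $1\in H^0(P)$ along a flag. Hence, for $r\geq2$,
\begin{equation}\label{orient}
\delta\rho^*o=\pm\tau_Y,\qquad \delta:H^{r-1}(D)\to H^r_c(Y^\circ).
\end{equation}
In the same way, the orientation class $o$ of $\Sk(X)$ pulls back to the class in $H^n(X_0)$ defined by $\tau_Z$, for a component $Z$ of $X_0$. If $f:X_t\to X_0\to\Sk(X)$ is the composition of $\rho$ with the specialization map, we obtain
\begin{equation}\label{torus}
f^*o=\pm{\rm PD}[T]\in H^n(X_t,\Z).
\end{equation}
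In particular $\tau_Y$ and $[T]$ are independent of $P$ up to sign.

\subsection{Perverse sheaves}

Fix a prime $p$ and write $\F=\F_p$. We use the middle perversity on algebraically constructible complexes of $\F$-vector spaces. On a smooth variety of dimension $n$, the constant sheaf $\F$ lies in $\pD^{\geq n}$.

\begin{theorem}[\cite{BBD}, \cite{Di}]\label{perv}
\begin{itemize}
\item[(i)] If $U$ is affine and $\cF\in\pD^{\geq r}(U)$, then $H^q_c(U,\cF)=0$ for $q<r$.
\item[(ii)] If $\cF\in\pD^{\geq n}$, and a subvariety $W$ is locally the zero set of $k$ functions, then $\cF|_W\in\pD^{\geq n-k}$.
\item[(iii)] If $j:V\to Y$ is an open embedding with $V$ smooth of dimension $n$, then $Rj_*\F\in\pD^{\geq n}(Y)$.
\item[(iv)] The nearby cycle complex $\psi=R\psi_t\F$ of a degeneration lies in $\pD^{\geq n}(X_0)$, and $H^*(X_0,\psi)=H^*(X_t,\F)$.
\end{itemize}
\end{theorem}

Part (iv) uses only the smoothness of $\cX\setminus X_0$. Both $Rj_*\F$ and $\psi$ are restrictions of direct images of constant sheaves. They therefore have a cup product and a unit $\F\to\cF$, and so do their restrictions to subvarieties. We call such complexes {\em multiplicative}.

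\subsection{Fixed points and recognition of manifolds}

Let $g$ be an automorphism of finite order of a complete local $\C$-algebra $R$, and suppose that it fixes only the closed point. Then $R$ is equivariantly finite over a power series ring $A$ on which $g$ acts linearly without the eigenvalue $1$. For a finite equivariant $R$-module $M$, put
\[
L(g,M)=\frac{\sum_q(-1)^q\,{\rm tr}\,(g\,|\,{\rm Tor}^A_q(M,\C))}{\det(1-g\,|\,\mathfrak m_A/\mathfrak m_A^2)} .
\]
This number is independent of $A$, and it is additive in exact sequences.

\begin{theorem}[\cite{BFQ}]\label{lef}
If $g$ is an automorphism of finite order of a projective variety $V$, with finitely many fixed points, then
\[
\sum_q(-1)^q\,{\rm tr}\,(g\,|\,H^q(V,\cO_V))=\sum_{g(x)=x}L(g,\widehat{\cO}_{V,x}).
\]
\end{theorem}

The next theorem is due to Edwards for $n\geq5$, and follows from Perelman's theorem for $n=4$.

\begin{theorem}[\cite{Ed}, \cite{GS}, \cite{MT}]\label{edw}
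Let $K$ be a finite simplicial complex which is an integral homology $n$-manifold, $n\geq3$. If the link of each vertex is simply connected, then $K$ is a topological manifold.
\end{theorem}

\section{Affine open subsets of Calabi-Yau pairs}

The interior of a maximal Calabi-Yau pair need not be affine. In this section we shrink it to an affine variety without changing the dual complex.

\begin{theorem}\label{affine}
Let $(Y,D)$ be a maximal Calabi-Yau pair of dimension $r$, and let $L$ be an ample line bundle on $Y$. Then there are a section $\theta$ of a power of $L$ vanishing on $D$, and a Calabi-Yau pair $(Y^*,D^*)$ crepant birational to $(Y,D)$, with the following properties.
\begin{itemize}
\item[(i)] The birational map identifies $Y^*\setminus D^*$ with $U=Y\setminus\{\theta=0\}$.
\item[(ii)] $D^*$ is the support of an effective ample divisor.
\item[(iii)] Extension by zero $H^r_c(U,\Z)\to H^r_c(Y^\circ,\Z)$ sends $\tau_{Y^*}$ to $\pm\tau_Y$.
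\end{itemize}
\end{theorem}

For a nonzero section $\theta$ of a positive power of $L$ which vanishes on $D$, let $U_\theta=Y\setminus\{\theta=0\}$ and
\[
R_\theta=\{h\in\cO(U_\theta)\ |\ v(h)\geq0\mbox{ for every lc place }v\}.
\]
Take a log resolution $\mu:W\to Y$ of $(Y,{\rm div}\,\theta)$ which carries an effective exceptional divisor whose negative is $\mu$-ample. Let $B$ be the reduced preimage of ${\rm div}\,\theta$, and let $E$ be the sum of the remaining exceptional divisors. Since $(Y,D)$ is log canonical and $U_\theta$ is canonical,
\[
G={\rm div}_W\Omega+B\sim K_W+B
\]
is effective and supported on $B+E$. The components of $B$ which do not occur in $G$ are exactly those which are lc places. We have
\begin{equation}\label{ring}
R_\theta=\bigcup_{m\geq0}H^0(W,mG).
\end{equation}
Indeed, if $h\in\cO(U_\theta)$ has no pole along the lc places in $B$, then its poles lie in the support of $G$. Conversely, let $h\in H^0(W,mG)$. Then $h$ is regular on $U_\theta$ by normality, and $h\Omega^m$ is a section of $m(K_W+B)$. Such a section has a pole of order at most $m$ along every divisor over $W$, so $v(h)\geq0$ for every lc place $v$. This argument also shows that membership in $R_\theta$ can be tested on the finitely many lc places in $B$.

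We will use the following standard fact twice. A monomial valuation at a point stratum of $D$, with rationally independent weights, has log discrepancy zero. On any log resolution it is therefore monomial at a point where $r$ polar divisors of $\Omega$ meet (cf. \cite{JM}).

\begin{lm}\label{const}
There is a section $\theta$ as above with $R_\theta=\C$.
\end{lm}

\begin{proof}
Choose $\theta\in H^0(Y,L^k)$ so that the transcendence degree of $R_\theta$ is as small as possible, and suppose that $R_\theta$ contains a nonconstant function $h_0$. On a log resolution where $h_0$ is a morphism to $\mathbb{P}^1$, take a point $Q$ at which $r$ polar divisors of $\Omega$ meet. The blow-up of $Q$ defines an lc place $v_0$. Since $v_0(h_0)\geq0$, the value $h_0(Q)$ is finite. After subtracting it, we have $v_0(h_0)>0$.

Let $(Y',D')\to(Y,D)$ be a $\Q$-factorial dlt modification on which $v_0$ and all the lc places in $B$ appear as divisors. Write $D'=\sum_{i\geq0}D_i$, with corresponding valuations $v_i$. The numbers $a_i=v_i(\theta)/k$ are positive, since $\theta$ vanishes on $D$. For $s\geq0$ consider the divisor
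\[
M_s=L-\sum_i a_iD_i-sD_0
\]
on $Y'$. It is pseudoeffective exactly for $s$ in an interval $[0,s_0]$. For small rational $\eta>0$ and bounded $s$,
\[
\eta M_s\sim_{\R}K_{Y'}+\Big(D'-\eta\sum_i a_iD_i-\eta sD_0\Big)+\eta L .
\]
The boundary in parentheses is klt, and $L$ is nef and big on $Y'$. By the rationality and nonvanishing theorems of \cite{BCHM} (Corollary 1.1.5 and Theorem D), $s_0$ is rational and a multiple of $M_{s_0}$ is effective. Thus, for some multiple $k'$ of $k$, there is a nonzero $\theta'\in H^0(Y,L^{k'})$ with
\[
v_i(\theta')\geq k'a_i\quad\mbox{for all }i,\qquad v_0(\theta')=k'(a_0+s_0).
\]
In particular $\theta'$ vanishes on $D$.

Let $h\in R_{\theta'}$ be nonzero. For large $N$, the product $h\theta'^N$ is a section of $L^{Nk'}$ with $v_i(h\theta'^N)\geq Nk'a_i$ for all $i$. The maximality of $s_0$ gives $v_0(h)=0$. Moreover, the quotients of $\theta'^N$ and of $h\theta'^N$ by $\theta^{Nk'/k}$ both belong to $R_\theta$. Hence the fraction field of $R_{\theta'}$ is contained in that of $R_\theta$. The valuation $v_0$ is trivial on the smaller field and nontrivial on the larger one, so the extension is not algebraic. This contradicts the choice of $\theta$.
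\end{proof}

\noindent{\bf Proof of Theorem \ref{affine}:}
Take $\theta$ from Lemma \ref{const}, and let $W,B,E,G$ be as above. By (\ref{ring}), $K_W+B$ has Kodaira dimension zero. Since $B$ is the support of the big and semiample divisor $\mu^*{\rm div}\,\theta$, it is $\Q$-linearly equivalent to a big klt boundary. By \cite{BCHM}, $K_W+B$ has a good minimal model, on which it is trivial. Thus $G$ equals the negative part of its divisorial Zariski decomposition.

A large multiple of $\mu^*{\rm div}\,\theta$, minus a suitable effective exceptional divisor, is ample. After a small perturbation we obtain an ample $\R$-divisor $H=A-E'$, where $E'\geq0$ is supported on $E$, and $A=\sum c_iB_i$ has support $B$, with coefficients $c_i>0$ which are linearly independent over $\Q$. For a general $H'\sim_\R H$ and small $\epsilon>0$, the pair $(W,B+\epsilon(H'+E'))$ is dlt, and
\[
K_W+B+\epsilon(H'+E')\sim_\R G+\epsilon A .
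\]
The boundary has an ample part, so by \cite{BCHM} a minimal model program ends with a $\Q$-factorial dlt good minimal model $\phi:W\dashrightarrow W'$. The multiplicities of the negative part are lower semicontinuous (\cite{Na}, Chapter III). So for small $\epsilon$ the map $\phi$ contracts every component of $G$. Put $B'=\phi_*B$ and $A'=\phi_*A$. Then ${\rm div}_{W'}\Omega=-B'$, so $(W',B')$ is a maximal Calabi-Yau pair crepant birational to $(Y,D)$. Also $A'$ is big and semiample.

Let $c:W'\to Y^*$ be the contraction defined by $A'$, and let $D^*=c(B')$. Then $c_*A'$ is ample with support $D^*$, and rational approximation gives (ii).

If a curve $\Gamma$ is contracted by $c$, then $\sum c_i(B_i'\cdot\Gamma)=0$. By the independence of the $c_i$, we get $B_i'\cdot\Gamma=0$ for each component $B'_i$ of $B'$. So each $B_i'$ is a union of fibres of $c$. In particular no contracted curve passes through a point stratum, and $c$ is an isomorphism near these points. Every log canonical centre of $(Y^*,D^*)$ is the image of a stratum of $B'$, and so contains the image of a point stratum. Hence $(Y^*,D^*)$ is dlt, and it is a Calabi-Yau pair.

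The variety $Y^*\setminus D^*$ is affine by (ii), and its ring of functions is
\[
\bigcup_mH^0(W',\lfloor m\epsilon A'\rfloor)=\bigcup_mH^0(W,\lfloor m(G+\epsilon A)\rfloor)=\cO(U_\theta).
\]
This proves (i).

For (iii), take a common log resolution of $(Y,{\rm div}\,\theta)$ and $(Y^*,D^*)$. Let $v$ be a monomial valuation with rationally independent weights at a point stratum $P$ of $D$. It is also monomial at a point $Q$ of the resolution, and at a point stratum $P^*$ of $D^*$. The coordinates at $P$, and those at $P^*$, are units times monomials in the coordinates at $Q$. The two matrices of exponents are unimodular, because the values of each system of coordinates form a basis of the value group of $v$. A small torus around $Q$ lies in $U^{\rm reg}$. By unimodularity it is homologous, up to sign, to the standard torus in the punctured polydisc at $P$, and also in the one at $P^*$. This gives (iii).
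\hfill$\Box$

\section{Homology of the links}

The next proposition is the reason why the torus controls torsion.

\begin{prop}\label{key}
Let $(Y,D)$ be a maximal Calabi-Yau pair of dimension $r\geq3$, such that $\cD(D)$ is an $\F$-homology manifold. Suppose that there is a multiplicative complex $\cF\in\pD^{\geq r}(Y^\circ)$ such that the image of $\tau_Y$ in $H^r_c(Y^\circ,\cF)$ is not zero. Then $\cD(D)$ has the $\F$-homology of $S^{r-1}$.
\end{prop}

\begin{proof}
Take $U$ and $(Y^*,D^*)$ from Theorem \ref{affine}. By Theorem \ref{pairs}, $\Sigma=\cD(D^*)$ is homeomorphic to $\cD(D)$, and it is connected and orientable. Suppose that $H^q(\Sigma,\F)\neq0$ for some $0<q<r-1$. By Poincar\'e duality, the orientation class is a product
\[
o=a\cup b,\qquad 1\leq\deg a,\ \deg b\leq r-2 .
\]

Let $H^*_\infty(U,\cF)$ be the direct limit of $H^*(U\setminus K,\cF)$ over the compact subsets $K$ of $U$. There is an exact sequence
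\[
H^j(U,\cF)\longrightarrow H^j_\infty(U,\cF)\stackrel{\delta}{\longrightarrow}H^{j+1}_c(U,\cF).
\]
A class on $D^*$ extends to a neighborhood of $D^*$. Together with $\rho^*$ and the unit of $\cF$, this gives a ring homomorphism
\[
\lambda:H^*(\Sigma,\F)\to H^*(D^*,\F)\to H^*_\infty(U,\F)\to H^*_\infty(U,\cF).
\]
Since $U$ is affine, Theorem \ref{perv}(i) gives $H^{j+1}_c(U,\cF)=0$ for $j\leq r-2$. Hence $\lambda(a)$ and $\lambda(b)$ are restrictions of classes in $H^*(U,\cF)$. So is their product $\lambda(o)$, and therefore $\delta\lambda(o)=0$.

By (\ref{orient}), $\delta\lambda(o)$ is the image of $\pm\tau_{Y^*}$ in $H^r_c(U,\cF)$. Extending by zero and using Theorem \ref{affine}(iii), we find that $\tau_Y$ maps to zero in $H^r_c(Y^\circ,\cF)$. This is a contradiction.
\end{proof}

\begin{theorem}\label{modp}
Let $X$ be a maximal degeneration of Calabi-Yau $n$-manifolds, and let $p$ be a prime which does not divide $[T]$. Then $\Sk(X)$ is an $\F_p$-homology manifold, and $f^*:H^*(\Sk(X),\F_p)\to H^*(X_t,\F_p)$ is injective.
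\end{theorem}

\begin{proof}
We show, by induction on $r=\dim Z$, that $\cD(D_Z)$ has the $\F$-homology of $S^{r-1}$ for every stratum $Z$ of $X_0$. This is known for $r\leq3$. For larger $r$, the links in $\cD(D_Z)$ are the dual complexes of smaller strata. So by induction $\cD(D_Z)$ is an $\F$-homology manifold. It remains to check the hypotheses of Proposition \ref{key} for $\cF=\psi|_{Z^\circ}$.

Put $k=n-r$. Exactly $k+1$ components of $X_0$ pass through a point of $Z^\circ$. As $\cX$ is $\Q$-factorial, they are locally the zero sets of functions $s_0,\dots,s_k$. On $X_0$ we have $s_0\cdots s_k=0$, so $Z^\circ$ is locally the zero set in $X_0$ of the $k$ functions $s_1-s_0,\dots,s_k-s_0$. By Theorem \ref{perv}(ii) and (iv),
\[
\psi|_{Z^\circ}\in\pD^{\geq n-k}=\pD^{\geq r}.
\]

Choose a flag of strata $Z=Z_r\subset Z_{r+1}\subset\cdots\subset Z_n$, and consider
\[
H^r_c(Z_r^\circ,\psi)\stackrel{\partial}{\longrightarrow}\cdots\stackrel{\partial}{\longrightarrow}H^n_c(Z_n^\circ,\psi)\longrightarrow H^n(X_0,\psi)=H^n(X_t,\F).
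\]
These maps commute with the unit $\F\to\psi$. By (\ref{flag}) and (\ref{torus}), their composition sends the image of $\tau_Z$ to $\pm{\rm PD}[T]$, which is not zero mod $p$. Hence the image of $\tau_Z$ is not zero, and Proposition \ref{key} completes the induction.

Thus $\Sk(X)$ is a connected orientable $\F$-homology manifold. For any nonzero class $a\in H^*(\Sk(X),\F)$ of pure degree, there is a class $b$ with $a\cup b=o$. Then $f^*a\cup f^*b=\pm{\rm PD}[T]\neq0$, so $f^*a\neq0$.
\end{proof}

\section{Fundamental groups of the links and the sphere theorem}

The following proposition needs no assumption on the torus.

\begin{prop}\label{pi1}
Let $(Y,D)$ be a maximal Calabi-Yau pair of dimension $n\geq3$, and let $U$ be as in Theorem \ref{affine}. Suppose that $U$ is the scheme theoretic fibre $\{t=0\}$ of an affine family $\cU\to C$ whose other fibres are smooth, and that $(\cU,U)$ is plt. Then $\cD(D)$ is simply connected.
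\end{prop}

\begin{proof}
By Theorem \ref{affine}(ii), $Y^*$ is of Fano type: subtract from $D^*$ a small multiple of the ample divisor that it supports. So $\pi_1((Y^*)^{\rm reg})$ is finite by \cite{Br}. By Theorem \ref{pairs}, the group
\[
\Gamma=\pi_1(\cD(D^*))\cong\pi_1(\cD(D))
\]
is finite. The universal cover of $\cD(D^*)$ pulls back to a connected unramified $\Gamma$-cover of $D^*$. This cover extends to a neighborhood $N$ of $D^*$ in $Y^*$. We first extend it to all of $Y^*$, using the smoothing.

Embed $\cU$ as a closed subvariety of some $\C^m$. Choose $R$ so large that $U\cap\{|z|\geq R\}\subset N$, and that the sphere $|z|=R$ is transverse to the strata in $U$ of a Thom stratification for $t$. The cover of the compact set $U\cap\{R\leq|z|\leq R+1\}$ extends to a neighborhood of this set in $\cU$. For small $\eta>0$ we thus have an unramified $\Gamma$-cover of the shell
\[
\cU\cap\{R\leq|z|\leq R+1,\ |t|<\eta\}.
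\]
After decreasing $\eta$, the sets $K_t=\cU_t\cap\{|z|\leq R\}$, for $0<|t|<\eta$, form a fibre bundle of compact manifolds with boundary (cf. \cite{Le}). Each $K_t$ is a Stein domain of complex dimension $n$. By the Morse theory of Andreotti and Frankel, it is obtained from $\partial K_t$ by attaching cells of dimension at least $n\geq3$. Hence the inclusion $\bigcup_{t\neq0}\partial K_t\subset\bigcup_{t\neq0}K_t$ induces bijections on $\pi_0$ and $\pi_1$. Our cover therefore extends to an unramified $\Gamma$-cover of $\cN\setminus\{t=0\}$, where
\[
\cN=\cU\cap\{|z|<R+1,\ |t|<\eta\}.
\]
By the theorem of Grauert and Remmert, it extends further to a finite cover $\widetilde{\cN}\to\cN$ with $\widetilde\cN$ normal.

This cover is unramified over the shell, and every component of $\cN\cap\{t=0\}$ meets the shell. So it is unramified in codimension one. It follows that $(\widetilde{\cN},\{t=0\})$ is plt, and that the fibre $\{t=0\}$ of $\widetilde{\cN}$ is reduced and normal. We glue this fibre to the given cover of $D^*\cup(U\cap\{|z|>R\})$. The result is a normal projective variety $V$ with a $\Gamma$-action and $V/\Gamma=Y^*$. It is connected, because the preimage of $D^*$ is connected.

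Suppose that $g\in\Gamma$ is not the identity. Its fixed locus in $V$ is compact and lies over the affine variety $U$, so it is finite. In particular $V\to Y^*$ is unramified in codimension one, and $V$ is of Fano type. By Kawamata-Viehweg vanishing, $H^q(V,\cO_V)=0$ for $q>0$. Theorem \ref{lef} gives
\begin{equation}\label{one}
1=\sum_{g(x)=x}L(g,\widehat{\cO}_{V,x}).
\end{equation}
On the other hand, $g$ acts freely on $\widetilde{\cN}\setminus\{t=0\}$. So each of these points $x$ is an isolated fixed point in $\widetilde{\cN}$ as well. Since $t$ is invariant, the exact sequence
\[
0\longrightarrow\widehat{\cO}_{\widetilde{\cN},x}\stackrel{t}{\longrightarrow}\widehat{\cO}_{\widetilde{\cN},x}\longrightarrow\widehat{\cO}_{V,x}\longrightarrow0
\]
is equivariant. By additivity, $L(g,\widehat{\cO}_{V,x})=0$ for every $x$. This contradicts (\ref{one}), so $\Gamma$ is trivial.
\end{proof}

\begin{lm}\label{vertex}
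Let $X$ be a maximal degeneration of Calabi-Yau $n$-manifolds, $n\geq3$. Then the link of every vertex of $\Sk(X)$ is simply connected.
\end{lm}

\begin{proof}
Let $Y$ be a component of $X_0$, and let $L$ be a relatively ample line bundle on $\cX$. Apply Theorem \ref{affine} to $(Y,D_Y)$ and $L|_Y$. Since $\theta$ vanishes on $D_Y$, a high power of $\theta$ extends by zero to a section over $X_0$. By Serre vanishing, a further power lifts to $\cX$. The complement $\cU$ of the zero set of the lift is affine, and $\cU\cap X_0=U$. The pair $(\cU,U)$ is dlt with irreducible boundary, hence plt. Now Proposition \ref{pi1} applies.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t2}:}
Theorem \ref{modp} applies to every prime. It gives the injectivity statement, and shows that $\Sk(X)$ is an integral homology manifold. If $n\leq3$, all links are spheres. Let $n\geq4$, and pass to the barycentric subdivision. The links of the original vertices are simply connected by Lemma \ref{vertex}. The link of the barycentre of a $k$-cell, $k\geq1$, is the join of $S^{k-1}$ with the link of that cell. This is the suspension of a connected complex, so it is simply connected too. By Theorem \ref{edw}, $\Sk(X)$ is a topological manifold. It is closed and orientable by Theorem \ref{deg}.
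\hfill$\Box$\\

\noindent{\bf Proof of Theorem \ref{t1}:}
By Theorems \ref{t2} and \ref{deg}, $\Sk(X)$ is a closed simply connected manifold with the rational homology of $S^n$. Suppose that $H^*(\Sk(X),\Z)$ has $p$-torsion. Then it contains a torsion class $a$ which is not divisible by $p$, so the reduction of $a$ mod $p$ is not zero. Since $H^*(X_t,\Z)$ is torsion free, $f^*a=0$. This contradicts the injectivity of $f^*$ mod $p$. Hence $\Sk(X)$ is a simply connected integral homology sphere, and so a homotopy sphere. By the topological Poincar\'e conjecture (\cite{Ne}, \cite{Fr}, \cite{MT}), it is homeomorphic to $S^n$.
\hfill$\Box$\\

\noindent{\bf Proof of Theorem \ref{t3}:}
The links of the cells of positive dimension are dual complexes of maximal Calabi-Yau pairs of dimension at most three, so they are spheres. The link of a vertex is therefore a closed $3$-manifold. It is simply connected by Lemma \ref{vertex}, hence it is $S^3$ by Perelman's theorem (\cite{MT}). Thus $\Sk(X)$ is a closed piecewise linear $4$-manifold, and in particular it is smoothable.

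If $X_t$ is strict or irreducible hyperk\"ahler, then $\Sk(X)$ is simply connected by Theorem \ref{deg}, with $b_2=0$ or $b_2=1$ respectively. Its intersection form is then zero or $\langle\pm1\rangle$, and its Kirby-Siebenmann invariant vanishes. The conclusion follows from Freedman's classification \cite{Fr}.
\hfill$\Box$\\

\noindent{\bf Proof of Theorem \ref{t4}:}
We may assume that $n\geq4$. A small $\Q$-factorialization changes neither the smooth variety $Y^\circ$ nor the dual complex, so we may also assume that $Y$ is $\Q$-factorial. Let $j:Y^\circ\to Y$ be the inclusion, and put $\cF=Rj_*\F$.

Let $Z$ be a stratum of codimension $k$, or $Z=Y$ and $k=0$. Then $Z^\circ$ is locally the zero set of $k$ functions, so $\cF|_{Z^\circ}\in\pD^{\geq n-k}$ by Theorem \ref{perv}. The maps $\partial$ along a flag send the image of $\tau_Z$ to the class
\[
\pm\tau_Y\in H^n_c(Y^\circ,\F)=H_n(Y^\circ,\F),
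\]
which is not zero by assumption. As in the proof of Theorem \ref{modp}, Proposition \ref{key} shows by induction that $\cD(D)$ and all its links have the $\F_p$-homology of spheres. This holds for every $p$, hence with integer coefficients. Finally, $\cD(D)$ is simply connected by Proposition \ref{pi1}, applied to $\cU=U\times\mathbb{A}^1$.
\hfill$\Box$

\section{A Calabi-Yau fivefold with singular skeleton}

\noindent{\bf Proof of Theorem \ref{t5}:}
On $V=(\mathbb{P}^1)^6$ consider the involution
\[
\iota(x_1,\dots,x_6)=(x_1^{-1},x_2^{-1},x_3^{-1},x_4^{-1},-x_5,-x_6).
\]
It preserves the form $d\log x_1\wedge\cdots\wedge d\log x_6$. Using this form, we identify the sections of $-K_V$ equivariantly with the Laurent polynomials whose exponents lie in $\{-1,0,1\}^6$. The constant $1$ defines the toric boundary.

The involution has $64$ fixed points, all on the toric boundary. At each of them $d\iota=-{\rm Id}$, so $\iota$ acts trivially on the fibre of $-K_V$. As $-K_V$ is very ample, the invariant sections have no base points. Let $h$ be a general invariant section, and set
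\[
W_t=\{1+th=0\}\subset V .
\]
For small $t\neq0$, the hypersurface $W_t$ is smooth and misses the fixed points. It is a strict Calabi-Yau $5$-manifold by the Lefschetz theorem, and its residue form is $\iota$-invariant. Hence $X_t=W_t/\iota$ is a Calabi-Yau $5$-manifold with $\pi_1(X_t)=\Z/2$ and $h^{q,0}(X_t)=0$ for $0<q<5$.

By Bertini's theorem, $\{h=0\}$ is transverse to the toric strata. So along $W_0$ the total space of the family $W$ has local equations $z_1\cdots z_k=t$ or $z_1\cdots z_k=tw$. It is thus a dlt model with reduced central fibre and trivial log canonical class. A small $\Q$-factorialization has the same dual complex. Therefore $\Sk(W)$ is the dual complex of the toric boundary, which is the boundary of the cross-polytope in $\R^6$. The involution acts on it by the matrix ${\rm diag}(-1,-1,-1,-1,1,1)$.

The essential skeleton is the set of valuations at which the weight of the volume form is minimal (\cite{NX}), and this weight is preserved by the \'etale map $W\to X$. So, also after any base change, $\Sk(X)=\Sk(W)/\iota$ (cf. \cite{BM}). We obtain
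\[
\Sk(X)=(S^3*S^1)/\iota=\R\mathbb{P}^3*S^1,
\]
the double suspension of $\R\mathbb{P}^3$. It has dimension five, so $X$ is maximal. Its local homology at the points of $S^1$ contains $2$-torsion, so it is not a manifold.
\hfill$\Box$\\

\begin{remark}
By Theorem \ref{modp}, the class $[T]$ in this example is divisible by $2$.
\end{remark}

\end{document}
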